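\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\conv}{conv}
\newcommand{\X}{\mathcal{X}}

\title{Exact learning of polytopes in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an intersection of $k$ halfspaces over $\{0,1\}^n$ can be learned exactly, from counterexamples alone, in time $\exp\{O(n^{3/4}\log^2(nk))\}$. The coefficients are arbitrary real numbers, there is no margin condition, and the counterexamples may be chosen by an adversary who sees the state of the learner. The same bound holds for the number of mistakes in online prediction, and it extends to integer grids. Earlier subexponential algorithms for arbitrary coefficients require independent random examples. Our learner combines committees of random linear classifiers, each acting inside an ellipsoid. The ellipsoids are selected from a pool generated by random sums of counterexamples, and a lattice volume limits how often they need to be refined. For polynomially bounded integer coefficients a single ellipsoid suffices, and the exponent $3/4$ improves to $1/2$.
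\end{abstract}

\section{Introduction}

In exact learning, a learner repeatedly proposes a classifier and is shown a point on which it is wrong, until no such point remains. The model is due to \citet{Angluin88}, and is equivalent to the online mistake-bound model of \citet{Littlestone88}. It makes no assumption about how the data arise. One of its basic results is that a single halfspace over $\{0,1\}^n$ can be learned in polynomial time, however large its coefficients may be \citep{MaassTuran94}.

Intersections of halfspaces have proved much harder, because a negative example does not reveal which inequality it violates \citep{Baum90}. The number of counterexamples is not the obstacle, since a majority vote over all consistent polytopes needs only polynomially many. The difficulty is to improve on the running time $2^{O(n)}$ of simply storing every counterexample. Efficient exact learners are known for certain geometric classes in fixed dimension \citep[e.g.][]{BGGM98}. In high dimensions, the standard technique is to write the target as the sign of a low-degree polynomial, which works for sufficiently small coefficients \citep{KOS04}. It fails in general: \citet{Sherstov13} exhibited an intersection of two halfspaces that requires degree $\Omega(n)$.

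There has recently been considerable progress in the weaker PAC model, where the examples are independent and a small error is allowed. \citet{APS26} learn any function of $k$ halfspaces in time $\exp\{n^{1/2}(\log n)^{O(k)}\}$, and \citet{Lu26} obtains $\exp\{O(n^{1/2})\}$ for an intersection of two. An agnostic algorithm with exponent $O(n/\log\log n)$ covers formulas with $n^{2-\beta}$ halfspace leaves, for fixed $\beta>0$ \citep{Comp26}. Closest to our work, \citet{PV26} learn intersections of $k$ halfspaces with integer coefficients at most $B$, with exponent $O(\{n\log(nB)\log k\}^{1/2})$. This gives nothing for general halfspaces, which can require $\log B$ of order $n\log n$ \citep{Hastad94}. All of these algorithms rely on the test point having the same distribution as the training data. There is no general way to remove that assumption: if one-way functions exist, then some classes are efficiently PAC learnable but not efficiently learnable in the mistake-bound model \citep{Blum94}. We have found no published exact learner for polytopes with arbitrary coefficients that runs in time $2^{o(n)}$.

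In this paper we give such a learner. Its running time on $\{0,1\}^n$ is $\exp\{O(n^{3/4}\log^2(nk))\}$, which is $2^{o(n)}$ whenever $\log k=o(n^{1/8})$.

The argument has three parts. First, we study a voting rule that acts inside a given ellipsoid. It quickly learns to reject every point that violates an inequality by a large amount, measured on the scale of that ellipsoid. Second, we show that if a violation is not large in this sense, even after the inequality has been rewritten, then all points near the corresponding hyperplane fit in an ellipsoid of appreciably smaller volume relative to the integer lattice. Third, we find such ellipsoids without knowing the hyperplane. Here the key observation is that a sum of $n^{3/4}$ counterexamples cannot record which points were added, so in any long sequence some later counterexamples can take the place of one of the summands. The process is then repeated inside the smaller ellipsoids.

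Several ingredients have antecedents. Sampling a halfspace from the convex set consistent with all positive examples and a few negative ones, and the resulting volume calculation, are the ideas of \citet{PV26}; our voting rule is an online version of their method. A low voting threshold is used to trade one type of mistake for the other by \citet{HLL00}. Our selection of ellipsoids adapts the weighting scheme of \citet{LW94} in the manner of online set cover \citep{AAABN09}. We also use the classical vertex argument for bounding weights \citep{MTT61}, a determinant potential for integer data as in \citet{DV04}, and the entropy increments of a random walk \citep{KV83}.

Section~\ref{sec:vote} introduces the voting rule and treats bounded coefficients, and Section~\ref{sec:cells} develops the geometry. The full learner and the main result, Theorem~\ref{thm:main}, are in Section~\ref{sec:main}. Section~\ref{sec:comp} deals with computation and Section~\ref{sec:disc} with the questions that remain. All proofs are in the Appendix.

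Logarithms and entropies are to base 2, and implied constants are absolute. We write $[M]:=\{1,\ldots,M\}$, and $F^*$ for the space of linear forms on a subspace $F$. If $\Lambda$ is a lattice and $Q$ is a positive definite quadratic form on its span, then $\covol_Q(\Lambda)$ is the volume of a fundamental domain in the Euclidean structure given by $Q$.

\section{A generic voting rule}
\label{sec:vote}

Fix integers $n,k\geq2$ and $q\geq1$. Let $d:=n+1$ and
\[
\X:=\{1\}\times\{0,1,\ldots,q\}^n\subseteq\mathbb{Z}^d,
\]
so that $q=1$ gives the Boolean cube. The target is determined by unknown linear forms $g_1,\ldots,g_k$ on $\mathbb{R}^d$. A point $x\in\X$ is \emph{positive} if $g_j(x)\geq0$ for every $j$, and \emph{negative} otherwise. As $\X$ is finite, this also covers strict inequalities.

The learner knows $n$, $k$ and $q$. At each stage it holds a deterministic classifier, which accepts or rejects each point of $\X$. An adversary, who knows all the random choices made so far, supplies a \emph{counterexample} together with its label: either a negative point that is accepted or a positive point that is rejected. The learner then updates its classifier, and the process ends when no counterexample exists. The \emph{cost} of a run is the sum of the number of counterexamples, the number of bit operations spent on updates, and the largest number of bit operations needed to evaluate one of the classifiers at a point. In online prediction the learner updates only after a mistake, so the cost also bounds the number of mistakes and the time per trial.

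A \emph{cell} is a pair $E=(F,Q)$, where $F$ is a non-zero subspace of $\mathbb{R}^d$ and $Q$ is a positive definite rational quadratic form on $F$, such that the \emph{region}
\[
\X_E:=\{x\in\X\cap F:Q(x)\leq1\}
\]
spans $F$. For $w\in F^*$, let $\|w\|_E:=\sup\{|w(u)|:u\in F,\ Q(u)\leq1\}$. The \emph{root cell} $E_0$ has $F=\mathbb{R}^d$ and $Q(u)=\|u\|_2^2/(dq^2)$. Its region is $\X$.

The voting rule on a cell $E$ has integer parameters $W,\tau\geq1$, and we put $b:=\lceil d\log(2W)/\tau\rceil$. It stores a set $P$ of positive points of $\X_E$ and a list $x_1,x_2,\ldots$ of negative points of $\X_E$, both initially empty. The list may contain repetitions. A set $T$ of list positions is \emph{viable} if some $w\in F^*$ satisfies
\[
\|w\|_E\leq W,\qquad w\geq0\text{ on }P,\qquad w(x_t)\leq-2\text{ for }t\in T.
\]
In that case the convex body
\[
K_T:=\{w\in F^*:\|w\|_E\leq2W,\ w\geq-1\text{ on }P,\ w(x_t)\leq-1\text{ for }t\in T\}
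\]
contains a ball of radius 1 for the norm $\|\cdot\|_E$. Let
\[
p_T(x):=\frac{\vol\{w\in K_T:w(x)\leq-1\}}{\vol K_T}.
\]
For every viable $T$ with $|T|<\tau$, we draw a \emph{committee} of independent, nearly uniform points of $K_T$. It rejects $x\in\X_E$ if a proportion at least $2^{-b-1}$ of its members have $w(x)\leq-1$. The rule rejects $x$ if some committee does, and all its committees are redrawn whenever it stores a point.

Call a committee \emph{accurate} if it rejects every $x\in\X_E$ with $p_T(x)\geq2^{-b}$, and no $x\in\X_E$ with $p_T(x)<2^{-b-2}$. Committees of size $O(2^b\log(|\X|/\eta))$ are accurate with probability at least $1-\eta$; see Section~\ref{sec:comp}.

\begin{proposition}
\label{prop:vote}
Suppose that all committees are accurate, that the rule did not reject any list point when it arrived, and that it rejected each point of $P$ when it arrived.
\begin{enumerate}
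\item[(a)] If $\|w^*\|_E\leq W$ and $w^*\geq0$ at all positive points of $\X_E$, then fewer than $\tau$ positions $t$ satisfy $w^*(x_t)\leq-2$.
\item[(b)] If the list has length at most $M$, then
\[
|P|\leq\bigl\{2^{b+2}d\log(2W)+1\bigr\}\sum_{i<\tau}\binom{M}{i}.
\]
\end{enumerate}
\end{proposition}

Part (a) places no restriction on the other points of the list, which will be important later. When the coefficients are small, it applies to every negative point, and we obtain the bound of \citet{PV26} in the exact model.

\begin{theorem}
\label{thm:small}
Suppose that $g_1,\ldots,g_k$ have integer coefficients of absolute value at most a known $B\geq1$. For suitable $W$ and $\tau$, with probability at least $3/4$ the voting rule on $E_0$ identifies the target at cost at most
\[
k^{O(1)}\exp\Bigl[O\bigl(\{n\log(nqB)\log k\}^{1/2}\bigr)\Bigr].
\]
\end{theorem}

\section{Choosing good cells}
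\label{sec:cells}

For general coefficients, we pass to smaller cells. Define the \emph{size} of $E=(F,Q)$ by
\[
\psi(E):=\dim F-\log\covol_Q(F\cap\mathbb{Z}^d).
\]
The lattice contains $\dim F$ independent vectors with $Q\leq1$, so Hadamard's inequality gives $\psi(E)\geq0$. With $L:=\lceil\log(nkq)\rceil$, we also have
\[
\psi_0:=\psi(E_0)=d+\frac d2\log(dq^2)\leq2dL.
\]

Given a non-empty set $R\subseteq\X_E$, let $F_R$ be its span, and for $u\in F_R$ put
\[
Q_R(u):=\min\biggl\{\sum_{y\in R}c_y^2:u=\sum_{y\in R}c_yy\biggr\}.
\]
This is the quadratic form of the pseudoinverse of $\sum_{y\in R}yy^T$. For $s\in\{0,1,2\}$, define
\[
Q_{R,s}:=\Bigl(1-\frac1d\Bigr)Q+\frac{Q_R}{d(4d)^s}\quad\text{on }F_R,\qquad E(R,s):=(F_R,Q_{R,s}).
\]
Since $Q_R\leq1$ on $R$, the region of $E(R,s)$ contains $R$, so $E(R,s)$ is a cell. The first term of $Q_{R,s}$ prevents it from being much larger than $E$, and the second makes it thin in directions where $R$ is thin. We measure the gain by
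\[
\Delta_s(R):=\psi(E)-\psi\bigl(E(R,s)\bigr).
\]

\begin{proposition}
\label{prop:drop}
Let $R\subseteq R'\subseteq\X_E$ be non-empty.
\begin{enumerate}
\item[(a)] For $s\in\{0,1,2\}$, we have $-1\leq\Delta_s(R')\leq\Delta_s(R)\leq\psi(E)$.
\item[(b)] If $s\in\{1,2\}$ and $x\in\X_E\setminus\X_{E(R,s)}$, then $\Delta_{s-1}(R\cup\{x\})\leq\Delta_{s-1}(R)-1$.
\end{enumerate}
\end{proposition}

Thus a growing set can escape from its own cell only a limited number of times. The next result connects these cells with the voting rule. It says that if a set near a hyperplane gives only a small gain, then the corresponding inequality can be replaced by one of moderate norm.

\begin{proposition}
\label{prop:weights}
Let $g$ be a linear form, let $\theta,\lambda>0$ and let $m,M\geq1$. Suppose that some non-empty $R\subseteq\X_E$ satisfies $|R|\leq M$, $\Delta_2(R)<\lambda$ and $|g|\leq m\theta$ on $R$. Then there exists $w^*\in F^*$ with
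\[
\|w^*\|_E\leq48\,m\,d^{5/2}M^{1/2}2^\lambda
\]
such that, for $x\in\X_E$, we have $w^*(x)\geq0$ if $g(x)\geq0$, and $w^*(x)\leq-2$ if $g(x)\leq-\theta$.
\end{proposition}

\section{A learner for arbitrary coefficients}
\label{sec:main}

Throughout this section and the associated proofs, $n$ exceeds a sufficiently large absolute constant. Set
\begin{gather*}
\lambda:=\lceil n^{1/4}\rceil,\qquad\mu:=\lceil n^{1/2}\rceil,\qquad m:=\lceil n^{3/4}\rceil,\qquad a:=\lambda L,\\
M:=2^{4a},\qquad G:=\Bigl\lfloor\frac{M}{4km}\Bigr\rfloor,\qquad\eta:=2^{-dL^2}.
\end{gather*}
Any fixed polynomial in $n$, $k$ and $L$ is then at most $2^a$. In particular, $G\geq M/(8km)$, and the norm bound in Proposition~\ref{prop:weights} is at most $M$.

The learner maintains a tree of cells, with root $E_0$. Each node runs its own voting rule, with $W=M$ and $\tau=\mu$. We describe how a node $E$ creates children as its list $x_1,x_2,\ldots$ grows. The \emph{time} at a node means the current length of its list.

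\subsection{Random sums of counterexamples}

Consider points $x_1,\ldots,x_M\in\X$ and a set $I\subseteq[M]$ with $|I|=mG$. Take positions $p_1<\cdots<p_i$ in $I$, where $1\leq i\leq m$, and let $z:=x_{p_1}+\cdots+x_{p_i}$. We call $h\in I$ a \emph{substitute} if $h\geq p_i$ and $z-x_h$ is a sum of $i-1$ points whose positions lie in $I$ and are less than $p_i$. The tuple $(p_1,\ldots,p_i)$ is \emph{rich} if it has more than $2^{-2a-2}G$ substitutes. A family $\mathcal{T}$ of tuples is \emph{universal} if it contains a rich tuple for every choice of $x_1,\ldots,x_M$ and $I$.

\begin{proposition}
\label{prop:sums}
Draw tuples independently, each with length uniform on $[m]$ and entries independent and uniform on $[M]$. With probability at least $1-\eta$, a family of
\[
2m(8km)^m\{M(nL+1)+dL^2\}=2^{O(n^{3/4}L)}
\]
such tuples is universal.
\end{proposition}

The learner draws $\mathcal{T}$ once, at the outset. Since universality concerns all sequences, it does not matter that the adversary sees $\mathcal{T}$.

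\subsection{Candidate cells}

Choose a time $t\leq M$, a tuple $(p_1,\ldots,p_i)\in\mathcal{T}$ with entries at most $t$, and a set $D\subseteq[t]$ with $|D|<\mu$. Let $z:=x_{p_1}+\cdots+x_{p_i}$, and put
\begin{equation}
\label{eq:R}
U:=\{x_h:h\in[t]\setminus D\},\qquad R_0:=\{y\in U:z-y\in(i-1)\conv U\}.
\end{equation}
Choose also a set $S\subseteq[M]$ with $|S|\leq\mu$, and let $R:=R_0\cup\{x_h:h\in S\}$. If $R$ is non-empty, then these choices give
\begin{itemize}
\item a \emph{candidate of type 1}, namely $E(R,1)$, provided that $\Delta_1(R)\geq\mu$;
\item a \emph{candidate of type 2}, namely $E(R,2)$, provided that $\Delta_2(R)\geq\lambda$.
\end{itemize}
The candidate becomes \emph{available} at time $\max(\{t\}\cup S)$. Candidates are indexed by the choices made, and the number $N$ of possible choices satisfies
\begin{equation}
\label{eq:N}
\log N\leq\log(|\mathcal{T}|M^{2\mu+2})=O(n^{3/4}L),\qquad\text{so that}\qquad\log N\leq dL\leq2^{2L}.
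\end{equation}

To see the purpose of \eqref{eq:R}, suppose that $g(z)<0$, and that deleting $D$ leaves only points with $g\geq-\theta$. Then $|g|\leq m\theta$ on $R_0$. So $R_0$ is confined to a slab around the unknown hyperplane, although it is computed without reference to $g$.

Let $\epsilon_1:=2^{-3a}$ and $\epsilon_2:=2^{-3L}$. The following result shows that a long list always produces a candidate that anticipates much of the rest of the list.

\begin{proposition}
\label{prop:popular}
Suppose that $\mathcal{T}$ is universal, that $\psi(E)\leq\psi_0$, and that the voting rule on $E$ satisfies the hypotheses of Proposition~\ref{prop:vote}. If its list reaches length $M$ then, for some $s\in\{1,2\}$, there is a candidate of type $s$ whose region contains at least $5\epsilon_sM$ of the list entries that arrive after it becomes available.
\end{proposition}

The two types offer different guarantees. Type 1 candidates may catch few points, but they reduce the size by a large amount. Type 2 candidates reduce it by less, but catch many more points.

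\subsection{Selecting the children}

There are too many candidates to retain them all. For each type $s$ separately, we divide $[M]$ into $r_s:=2^{2L}/\epsilon_s$ consecutive \emph{rounds} of integer length $\ell_s:=M/r_s$. Every candidate starts with weight 1. Before each round, we draw $2dL^2/\epsilon_s$ of the available type $s$ candidates, if there are any, independently and with probabilities proportional to their weights. These become children of $E$, permanently. After the round, each candidate that was available at its start has its weight multiplied by $1+u$, where $u$ is the proportion of the round's list entries that lie in its region.

Call a draw \emph{accurate} if the regions drawn cover every $x\in\X$ that a single draw would cover with probability at least $\epsilon_s$. Since $|\X|\leq2^{nL}$, a draw fails to be accurate with probability at most $2^{nL}e^{-2dL^2}\leq\eta$.

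\begin{proposition}
\label{prop:select}
Suppose that all draws are accurate, and that no list entry lies, when it arrives, in the region of a child of $E$. If the list reaches length $M$, then the region of each type $s$ candidate contains at most $4\epsilon_sM$ of the list entries that arrive after it becomes available.
\end{proposition}

\subsection{The combined classifier}

The learner rejects $x$ if some node has $x$ in its region and its voting rule rejects $x$. Counterexamples are handled as follows.
\begin{itemize}
\item A positive counterexample is added to the set $P$ of one node that rejected it.
\item A negative counterexample starts at the root. As long as it lies in the region of a child of the current node, it moves to such a child. It is appended to the list of the node at which it stops.
\end{itemize}
Committees are taken large enough to be accurate with probability at least $1-\eta$. Propositions~\ref{prop:popular} and~\ref{prop:select} together show that no list can reach length $M$, and this leads to our main result.

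\begin{theorem}
\label{thm:main}
There exist an absolute constant $C$ and a randomised learner with the following property. For all $n,k\geq2$ and $q\geq1$, every intersection of $k$ halfspaces over $\{0,1,\ldots,q\}^n$ and every adversary, with probability at least $3/4$ the learner identifies the target exactly at cost at most
\[
\exp\bigl\{Cn^{3/4}\log^2(nkq)\bigr\}.
\]
\end{theorem}

If the learner restarts with fresh randomness whenever it exhausts this budget or fills a list, then the failure probability falls to $\delta$ at the price of a factor $O(\log(1/\delta))$ in the cost.

\section{Computational considerations}
\label{sec:comp}

\subsection{Exact calculations}

We use three standard facts. For rational data, linear programs can be solved in polynomial time, and so can the problem of finding a basis of $F\cap\mathbb{Z}^d$ \citep{GLS88}. The same holds for minimising a convex quadratic function under linear constraints \citep{KTK79}.

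The set $R_0$ is found by one linear program for each $y\in U$. Viability is decided by minimising $\|w\|_E^2$, which also gives the centre of a unit ball in $K_T$. The tree has depth at most $\psi_0$, so the form $Q$ at any node is a combination of at most $\psi_0+1$ forms, and has bit length polynomial in $d$ and $L$. Finally, $4^{\psi(E)}$ is rational, so the gains $\Delta_s(R)$ can be compared exactly with $\lambda$ and $\mu$.

\subsection{Drawing the committees}

Let $K\subseteq\mathbb{R}^r$ be a convex body with a membership oracle, lying between given balls of radii $\rho_0$ and $\rho_1$. In time polynomial in $r$, $\log(\rho_1/\rho_0)$ and $1/\xi$, one can sample from a distribution within total variation distance $\xi$ of the uniform distribution on $K$, up to rounding to a fine grid \citep{DFK91,KLS97}. The one-dimensional marginals of the uniform distribution have densities at most $r/\rho_0$, so the effect of rounding on the probability of any halfspace can also be made smaller than $\xi$.

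We may therefore arrange that a committee member satisfies $w(x)\leq-1$ with probability within $2^{-b-4}$ of $p_T(x)$, for every $x\in\X_E$. In the two cases that define accuracy, this probability is respectively at least $(15/16)2^{-b}$ and at most $(5/16)2^{-b}$, whereas the voting threshold is $(1/2)2^{-b}$. Chernoff's inequality and a union bound over $\X$ give the committee size stated in Section~\ref{sec:vote}.

\section{Discussion and extensions}
\label{sec:disc}

Theorem~\ref{thm:main} shows that polytopes with polynomially many facets can be learned in subexponential time without random examples, a margin or a bound on the coefficients. We do not claim that the exponent $3/4$ is optimal. Ignoring logarithms, guessing a sum costs $m$ in the exponent, the voting rules cost $\mu a+n(a+\lambda)/\mu$, and the tree costs $na/\mu+n/\lambda$, where $a$ is about $n/m$. Our parameters balance these terms. For $n^{1/2}$ halfspaces, statistical query and lattice-based lower bounds in the PAC model have exponent $n^{1/2}$ up to logarithms \citep{KS07,Tiegel24}. Theorem~\ref{thm:small} reaches this level for polynomially bounded coefficients, and it would be interesting to do so in general.

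Three other questions remain. The dependence on $\log q$ enters through the entropy of a sum and through $\psi_0$, and one might hope to remove it from the exponent. Our classifiers are not themselves polytopes, and we do not know whether the same bound can be achieved with polytopes of comparable size. Finally, our results do not decide whether an intersection of two halfspaces can be learned in polynomial time.

\section{Appendix}

\begin{proof}[Proof of Proposition~\ref{prop:vote}]
Normalise volume so that the unit ball of $\|\cdot\|_E$ has volume 1. Then $\vol K_T\leq(2W)^d$ always, and $\vol K_T\geq1$ while $T$ is viable. For fixed $T$, the body $K_T$ can only shrink as $P$ grows.

(a) Suppose that $t_1<\cdots<t_\tau$ are such positions, and let $T_l:=\{t_1,\ldots,t_l\}$, with $T_0:=\emptyset$. The form $w^*$ shows that each $T_l$ is viable whenever it is defined. When $x_{t_l}$ arrived, the committee of $T_{l-1}$ did not reject it, so $p_{T_{l-1}}(x_{t_l})<2^{-b}$. At that moment, therefore, $\vol K_{T_l}<2^{-b}\vol K_{T_{l-1}}$. It follows that $\vol K_{T_\tau}<2^{-b\tau}(2W)^d\leq1$, a contradiction.

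(b) Charge each $x\in P$ to a set $T$ whose committee rejected it. Then $T$ was viable and $p_T(x)\geq2^{-b-2}$, so adding $x$ to $P$ multiplies $\vol K_T$ by at most $1-2^{-b-2}$. After $j$ charges, $\vol K_T\leq(2W)^d2^{-j2^{-b-2}}$. A further charge is therefore possible only if $j\leq2^{b+2}d\log(2W)$. Summing over $T$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Take $W:=2Bdq$ and $\tau:=\lceil\{d\log(2W)/\log k\}^{1/2}\rceil$, and pass every counterexample to the rule. Each form $2g_j$ has $\|2g_j\|_{E_0}\leq W$ and is non-negative at positive points. At each negative point, one of these forms is at most $-2$. While the committees are accurate, Proposition~\ref{prop:vote}(a) thus bounds the length of the list by $k\tau$. Now
\[
\sum_{i<\tau}\binom{k\tau}{i}\leq(ek)^\tau\qquad\text{and}\qquad b\leq\{d\log(2W)\log k\}^{1/2}+1.
\]
By Proposition~\ref{prop:vote}(b), the number of counterexamples has the stated order. So does the number of committees drawn, up to and including the first inaccurate one, and the bound on this number does not depend on $\eta$. Take $\eta$ to be a quarter of the reciprocal of that bound. Then all committees are accurate with probability at least $3/4$, and Section~\ref{sec:comp} bounds the running time.
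\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drop}]
Write $\Lambda:=F\cap\mathbb{Z}^d$, $\Lambda_R:=F_R\cap\mathbb{Z}^d$ and $c:=\dim F-\dim F_R$. Project $\Lambda$ onto the $Q$-orthogonal complement of $F_R$ in $F$, and let $v$ be the covolume of the resulting lattice, with $v:=1$ if $c=0$. Then $\covol_Q(\Lambda)=v\covol_Q(\Lambda_R)$. Hence, if $\kappa_i$ denote the eigenvalues of $Q_{R,s}$ relative to the restriction of $Q$ to $F_R$,
\begin{equation}
\label{eq:decomp}
\Delta_s(R)=c+\log\frac1v+\frac12\sum_i\log\kappa_i.
\end{equation}
Since $\X_E$ spans $F$, the projected lattice contains $c$ independent vectors of length at most 1, so $v\leq1$. Moreover, $\kappa_i\geq1-1/d$ and $(1-1/d)^d\geq1/4$. Thus $\Delta_s(R)\geq-1$. The bound $\Delta_s(R)\leq\psi(E)$ holds because sizes are non-negative.

For the remaining claims, it suffices to add one point $x\in\X_E$. Put $R^+:=R\cup\{x\}$.

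Suppose first that $x\notin F_R$. Then $Q_{R^+}=Q_R$ on $F_R$, and so $Q_{R^+,s}=Q_{R,s}$ there. Passing from $E(R,s)$ to $E(R^+,s)$ raises the dimension by 1. It multiplies the covolume by at most the $Q_{R^+,s}$-distance from $x$ to $F_R$, and this distance is at most 1. Hence $\Delta_s(R^+)\leq\Delta_s(R)-1$ for every $s$, which proves both claims in this case.

If $x\in F_R$, then $Q_{R^+,s}\leq Q_{R,s}$ on the same subspace, which completes the proof of (a). In the setting of (b), we have $Q_{R,s}(x)>1$ and $Q(x)\leq1$. Therefore $Q_R(x)>(4d)^s$, and so $Q_{R,s-1}(x)>4$. On the other hand, $Q_{R^+,s-1}(x)\leq1$. The eigenvalues of $Q_{R,s-1}$ relative to $Q_{R^+,s-1}$ are thus all at least 1, and one of them exceeds 4. The covolume falls by a factor of at least 2, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
By rescaling $g$, we may assume that $\theta=2$. Use the notation of \eqref{eq:decomp} with $s=2$, and let $\kappa:=\max(1,\max_i\kappa_i)$. Then $\Delta_2(R)\geq\log(\kappa^{1/2}/v)-1$, so
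\begin{equation}
\label{eq:kv}
\kappa^{1/2}/v\leq2^{\lambda+1}.
\end{equation}
On $F_R$ we have $Q_R\leq16d^3Q_{R,2}\leq16d^3\kappa Q$. By the Cauchy--Schwarz inequality, for $u\in F_R$,
\begin{equation}
\label{eq:gamma}
|g(u)|\leq2mM^{1/2}Q_R(u)^{1/2}\leq\gamma\,Q(u)^{1/2},\qquad\text{where }\gamma:=8m(d^3M\kappa)^{1/2}.
\end{equation}

Consider the polyhedron of forms $w\in F^*$ that agree with $g$ on $F_R$ and satisfy, for each $x\in\X_E$,
\[
w(x)\geq0\ \text{ if }g(x)\geq0,\qquad w(x)\leq0\ \text{ if }-2<g(x)<0,\qquad w(x)\leq-2\ \text{ if }g(x)\leq-2.
\]
It contains the restriction of $g$ to $F$. It contains no line, because $\X_E$ spans $F$. It therefore has a vertex $w^*$, and there are points $y_1,\ldots,y_c\in\X_E$, linearly independent modulo $F_R$, with $w^*(y_i)\in\{0,-2\}$.

Let $y_i^\perp$ be the component of $y_i$ that is $Q$-orthogonal to $F_R$. By \eqref{eq:gamma}, $|w^*(y_i^\perp)|\leq2+\gamma\leq2\gamma$. The vectors $y_i^\perp$ have length at most 1. They are independent elements of the projected lattice, so the parallelepiped that they generate has volume at least $v$. By Cramer's rule and Hadamard's inequality, any vector of length at most 1 in their span is a combination of them with coefficients of absolute value at most $1/v$. Splitting a vector of $F$ into its two orthogonal components, and using \eqref{eq:kv}, we obtain
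\[
\|w^*\|_E\leq\gamma+\frac{2c\gamma}{v}\leq\frac{3d\gamma}{v}\leq48\,m\,d^{5/2}M^{1/2}2^\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sums}]
Fix $x_1,\ldots,x_M$ and $I$, and divide $I$ into $m$ consecutive blocks of $G$ positions. Let $p_1,\ldots,p_m$ be independent, with $p_i$ uniform on the $i$th block. Put $Z_0:=0$ and $Z_i:=Z_{i-1}+x_{p_i}$, and write $H$ for Shannon entropy. By independence, $H(Z_i\mid p_i)=H(Z_{i-1})$, and so
\[
H(Z_i)-H(Z_{i-1})=\log G-H(p_i\mid Z_i).
\]
The left-hand sides sum to $H(Z_m)\leq n\log(mq+1)\leq nL\leq ma$. Hence there is an index $i$ with $H(p_i\mid Z_i)\geq\log G-a$.

For this $i$, let $J(z)$ be the set of positions $h$ in the $i$th block such that $z-x_h$ is a possible value of $Z_{i-1}$. Then $p_i\in J(Z_i)$. Let $\rho\in[G]$ be the number of elements $h\geq p_i$ of $J(Z_i)$, each of which is a substitute for $(p_1,\ldots,p_i)$. The pair $(Z_i,\rho)$ determines $p_i$, so
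\[
H(\rho)\geq H(p_i\mid Z_i)\geq\log G-a.
\]
If $u:=\mathbb{P}(\rho\leq2^{-2a-2}G)$, then conditioning on whether this event occurs gives
\[
H(\rho)\leq1+\log G-u(2a+2).
\]
Therefore $u\leq1/2$, and there are at least $G^i/2$ rich tuples of length $i$.

A random tuple is thus rich with probability at least
\[
\pi:=\frac{1}{2m(8km)^m}.
\]
There are at most $2^{M(nL+1)}$ choices of $(x_1,\ldots,x_M,I)$. The probability that $\mathcal{T}$ is not universal is therefore at most $2^{M(nL+1)}e^{-\pi|\mathcal{T}|}\leq\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:popular}]
Choose $g\in\{g_1,\ldots,g_k\}$ that is negative at $M/k$ or more of the list entries. Call a point $x\in\X_E$ with $g(x)<0$ \emph{deep} if there is a non-empty $R\subseteq\X_E$ such that $|R|\leq M$, $\Delta_2(R)<\lambda$ and $|g|\leq m|g(x)|$ on $R$. Call it \emph{shallow} otherwise.

If there are deep points, apply Proposition~\ref{prop:weights} with $\theta$ equal to the smallest value of $|g|$ among them. We obtain $w^*$, of norm at most $M=W$, that is non-negative at all positive points of $\X_E$ and at most $-2$ at all deep points. By Proposition~\ref{prop:vote}(a), the set $D^*$ of positions of deep list entries has $|D^*|<\mu$. This bound is trivial if there are no deep points. The list therefore has at least $M/k-\mu\geq2mG$ shallow entries.

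From now on, let $\theta$ be the largest value of $|g|$ among the shallow entries. Then $g(x_h)\geq-\theta$ for all $h\notin D^*$. Applying the definition to a shallow entry that attains this value, we see that
\begin{equation}
\label{eq:slab}
\Delta_2(R)\geq\lambda\quad\text{for every non-empty set $R$ of list points on which }|g|\leq m\theta.
\end{equation}

Let $I$ consist of the first $mG$ shallow positions, and take a rich tuple $(p_1,\ldots,p_i)\in\mathcal{T}$, with sum $z$. For $t\geq p_i$, let $R(t)$ be the set $R_0$ in \eqref{eq:R} obtained from this tuple, the time $t$ and $D=D^*\cap[t]$. These sets increase with $t$. If $y\in R(t)$ then, since $g(z)<0$,
\[
-\theta\leq g(y)=g(z)-g(z-y)\leq(i-1)\theta.
\]
Thus $|g|\leq m\theta$ on $R(t)$. Moreover, $x_h\in R(h)$ for every substitute $h$, because $z-x_h$ is a sum of $i-1$ earlier shallow entries. We distinguish two cases.

\emph{Case 1: $\Delta_1(R(h))\geq\mu$ for every substitute $h$.} Each $E(R(h),1)$ is then a type 1 candidate, available at time $h$. Go through the substitutes in increasing order, and mark the first. Thereafter, mark $h'$ if $x_{h'}$ lies outside the region of $E(R(h),1)$, where $h$ is the most recent mark. In that event $R(h')\supseteq R(h)\cup\{x_{h'}\}$, so Proposition~\ref{prop:drop} gives $\Delta_0(R(h'))\leq\Delta_0(R(h))-1$. Since $-1\leq\Delta_0\leq\psi_0$, there are at most $\psi_0+2\leq3dL$ marks. The entry at each unmarked substitute lies in the region of the candidate at the preceding mark. One of these candidates therefore contains at least
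\[
\frac{2^{-2a-2}G}{3dL}-1\geq\frac{2^{-2a}M}{96\,kmdL}-1\geq5\epsilon_1M
\]
entries that arrive after it becomes available.

\emph{Case 2: $\Delta_1(R(h))<\mu$ for some substitute $h$.} Start with $R:=R(h)$, and go through the $mG$ shallow entries that follow $I$. Whenever one lies outside the region of $E(R,2)$, add it to $R$. By Proposition~\ref{prop:drop}, each addition lowers $\Delta_1(R)$ by at least 1, so there are at most $\mu$ additions. We have $|g|\leq m\theta$ on $R$ throughout. By \eqref{eq:slab}, each of the at most $\mu+1$ cells $E(R,2)$ encountered is therefore a type 2 candidate. The first is available at time $h$, and each of the others is available on the arrival of the point just added. Every entry that is not added lies in the region of the current cell. One of these candidates thus contains at least
\[
\frac{mG-\mu}{\mu+1}\geq\frac{M}{32k\mu}\geq5\epsilon_2M
\]
entries that arrive after it becomes available.
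\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:select}]
Fix a type $s$, and omit it from the notation. Let $\Omega$ be the total weight of the candidates of this type, including those not yet available. Initially $\Omega\leq N$.

An entry that arrives during a round is not covered by the children drawn before that round. By accuracy, the candidates that were available at the start of the round and contain this entry have total weight at most $\epsilon\Omega$. Averaging over the entries of the round, we see that the update multiplies $\Omega$ by at most $1+\epsilon$. After all $r$ rounds, therefore, $\Omega\leq N(1+\epsilon)^r\leq N2^{2\epsilon r}$.

Suppose that a candidate contains $A$ entries from the rounds at whose start it was available. Since $1+u\geq2^u$ for $u\in[0,1]$, its final weight is at least $2^{A/\ell}$. By \eqref{eq:N}, $\log N\leq2^{2L}=\epsilon r$, and so
\[
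A\leq\ell(\log N+2\epsilon r)\leq3\epsilon M.
\]
The round during which the candidate became available contributes at most $\ell\leq\epsilon M$ further entries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n$ is bounded by an absolute constant, then storing all counterexamples has cost $(nq)^{O(1)}$, which suffices. Otherwise, use the learner of Section~\ref{sec:main}. Its \emph{random steps} are the choice of $\mathcal{T}$, the drawing of a committee and the drawing of children before a round. Conditionally on the past, each step fails to be universal or accurate, as appropriate, with probability at most $\eta$. We first consider the run up to the first failure.

\emph{The lists.} A negative counterexample is accepted by the combined classifier, so it is not rejected by the node at which it stops. It also lies in the region of no child of that node. A positive counterexample is stored only at a node that rejected it. Sizes decrease along each branch, so $\psi(E)\leq\psi_0$ at every node. The hypotheses of Propositions~\ref{prop:vote}, \ref{prop:popular} and~\ref{prop:select} therefore hold at every node. The conclusions of the last two are incompatible, so every list has length less than $M$.

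\emph{The tree.} A node has at most $B_s:=2dL^2r_s/\epsilon_s$ children of type $s$, where $\log B_1=O(a)$ and $\log B_2=O(L)$. An edge of type 1 reduces the size by at least $\mu$, and an edge of type 2 reduces it by at least $\lambda$. Sizes are non-negative, so a path from the root has at most $\psi_0/\mu$ edges of type 1 and at most $\psi_0/\lambda$ of type 2. A node is determined by the types of the edges on its path and the indices of the children chosen. Hence the number of nodes is at most
\[
2(2B_1)^{\psi_0/\mu}(2B_2)^{\psi_0/\lambda}=2^{O(dLa/\mu+dL^2/\lambda)}=2^{O(n^{3/4}L^2)}.
\]

\emph{The counterexamples.} At each node, $b=\lceil d\log(2M)/\mu\rceil=O(n^{3/4}L)$ and
\[
\sum_{i<\mu}\binom{M}{i}\leq M^\mu=2^{O(n^{3/4}L)}.
\]
By Proposition~\ref{prop:vote}(b), each node stores at most $2^{O(n^{3/4}L)}$ positive points. Every counterexample is stored at some node, so there are at most $2^{O(n^{3/4}L^2)}$ counterexamples in all.

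\emph{The cost.} At each node, the number of candidates, the number of committees and the size of each committee are all $2^{O(n^{3/4}L)}$. By Section~\ref{sec:comp}, an update or an evaluation takes time polynomial in these quantities, the number of nodes and the number of points stored. The cost up to the first failure is therefore $2^{O(n^{3/4}L^2)}$.

The same bound applies to the number of random steps up to and including the first failure. The probability that any failure occurs is consequently at most
\[
2^{O(n^{3/4}L^2)}\,2^{-dL^2}\leq\frac14
\]
for sufficiently large $n$. If none occurs, then the adversary runs out of counterexamples within the stated cost, and the final classifier agrees with the target on all of $\X$.
\end{proof}

\end{document}
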